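# CAT(0) groups have finite asymptotic dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every CAT(0) space of bounded geometry has finite asymptotic dimension. In particular, this holds for every CAT(0) group. On the way we prove Yu's property A for all spaces of bounded geometry that satisfy a weak convexity condition. This shows that all CAT(0) groups, Helly groups and systolic groups are exact.

## 1. Introduction

A metric space has *asymptotic dimension* less than $N$ if, for every $s$, it has a uniformly bounded cover such that every set of diameter at most $s$ meets at most $N$ members. It has *bounded geometry* if, after rescaling, there is a nondecreasing integer-valued function $\nu$ such that

$$\text{every 1-separated subset of a ball of radius } r \text{ has at most } \nu(r) \text{ points.}\tag{1}$$

Proper cocompact spaces have bounded geometry. So do complete manifolds with Ricci curvature bounded below, by the Bishop–Gromov inequality.

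It is a long-standing question, commonly attributed to Gromov [Gr], whether every group acting properly and cocompactly on a proper CAT(0) space has finite asymptotic dimension. It is recorded as open in November 2026 in [BCGO2]. Even the weaker conclusions of property A and of coarse embeddability into Hilbert space were open, both for CAT(0) groups and for systolic groups [BCGO1].

**Previous results.** Finite asymptotic dimension was known for:

- hyperbolic groups [Gr] and Coxeter groups [DJ];
- homogeneous Hadamard manifolds and Euclidean buildings [LSl], and general buildings [DS];
- finite-dimensional CAT(0) cube complexes [Wr];
- 3-dimensional Hadamard manifolds [JL1] and proper CAT(0) 3-manifolds [PS];
- systolic complexes with almost flat intervals [BCGO2].

Property A was also known for uniformly locally finite *fit* systolic complexes [BCGO1].

**Theorem A.** *Every CAT(0) space of bounded geometry has finite asymptotic dimension. In particular, so do all CAT(0) groups, including the fundamental groups of closed nonpositively curved manifolds, and all Hadamard manifolds with Ricci curvature bounded below.*

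We assume neither finite topological dimension nor geodesic completeness. Bounded geometry cannot be weakened to properness, by examples of Fukaya and Matsuka based on work of Kondo (see [BCGO2, §1]). Our bound depends only on $\nu$. It is far from sharp, and we do not obtain the linear control on diameters that several of the results above provide.

Say that a metric space $X$ has *coarse homotheties* if there are $C\ge1$ and maps $H=H_{v,\theta}\colon X\to X$, for $v\in X$ and $0<\theta\le1$, such that

$$d(Hx,x)\le(1-\theta)d(v,x)+C,\qquad d(Hx,Hx')\le C\theta\, d(x,x')+C.$$

**Theorem B.** *Every space of bounded geometry with coarse homotheties has property A.*

Contracting along geodesics towards $v$ gives coarse homotheties in every space with a conical geodesic bicombing. This includes CAT(0) spaces, Busemann spaces and injective spaces [La, Prop. 3.8]. The condition is invariant under rough isometries, so it holds for coarsely injective spaces, such as Helly graphs [JL2, Prop. 5.2]. It holds by definition for geodesic coarsely convex spaces, which include the 1-skeleta of systolic complexes [OP, FO].

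Hence all CAT(0), Helly and systolic groups have property A. They are therefore exact [Oz] and coarsely embeddable into Hilbert space [Yu].

**Method and credits.** We use a technical device from the work of Jørgensen and Lang on higher-rank hyperbolicity [JL2], which is to replace coarsely Lipschitz maps by Lipschitz maps into the injective hull (proof of their Theorem 5.1). In §3 we combine this with Kakutani's Hellinger-affinity argument to prove Theorem B. Jørgensen and Lang also make an obstruction produce a large flat box, whose dimension is then bounded by packing (their Proposition 4.3 and Theorem 1.4). In §4 we use a similar dichotomy to construct random maps that make bounded sets almost Euclidean. That step is also a quantitative relative of the Adams–Ballmann theorem [AB].

In §5 we remove the randomness using barycentres and a Browder–Halpern iteration. In §6 we extract coherent flats using a variant of John's ellipsoid. In §7 we build covers in the spirit of the long thin covers of Bartels, Lück and Reich [BLR].

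## 2. Conventions

Balls $B(x,r)$ are closed, and $B^k(r)$ is the ball about $0$ in $\mathbb R^k$. For a map $f$ between metric spaces, the *excess* and the *distortion* are

$$\operatorname{exc}f=\sup_{z,z'}\big(d(fz,fz')-d(z,z')\big),\qquad \sup_{z,z'}\big|d(fz,fz')-d(z,z')\big|.$$

The *displacement* of a self-map is $\sup_z d(fz,z)$.

Fix $\nu$ and put $n=\nu(3)$. In a space $X$ satisfying (1), let $V$ be a maximal 1-separated set. For each $z\in X$ fix a point $[z]\in V$ within distance 1 of $z$. An *$r$-proper colouring* of $V$ gives different colours to distinct points at distance at most $r$. There is one with $\nu(r)$ colours.

Let $\mathcal X$ be the class of bounded complete CAT(0) spaces satisfying (1). For these spaces $V$ is finite. **In §§4–7, $X\in\mathcal X$, and all constants depend only on $\nu$ and the stated parameters, never on $X$.** Random maps and random partitions take finitely many values.

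Write $\sigma(x,y,\theta)$ for the point at fraction $\theta$ of the geodesic from $x$ to $y$. We use convexity of the metric, the fact that ultralimits of CAT(0) spaces are CAT(0) [BH], and the following two standard facts about complete CAT(0) spaces.

*Parallel sets* [KL, §2.3]. The union of the $k$-flats at finite Hausdorff distance from a given $k$-flat is convex. It splits as $Y\times\mathbb R^k$, with these flats as the slices $\{y\}\times\mathbb R^k$.

*Barycentres* [St, §§4, 6]. A finitely supported probability measure $\mu$ has a barycentre, which lies in every ball containing its support. With $\operatorname{Var}\mu=\int d(\operatorname{bar}\mu,\cdot)^2d\mu$, every point $z$ satisfies

$$\int d(z,\cdot)^2\,d\mu\ \ge\ \operatorname{Var}\mu+d(z,\operatorname{bar}\mu)^2.\tag{2}$$

If random points $Z,Z'$ have laws $\mu,\mu'$, then $d(\operatorname{bar}\mu,\operatorname{bar}\mu')\le\mathbb E\,d(Z,Z')$.

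## 3. Property A

Property A means that for all $r,\varepsilon>0$ there are probability measures $\mu_x$ on $V$, supported uniformly close to $x$, with $\|\mu_x-\mu_{x'}\|_1\le\varepsilon$ whenever $d(x,x')\le r$. So the following proposition proves Theorem B.

**Proposition 1.** *Let $X$ satisfy (1) and have coarse homotheties with constant $C$. There are $b,K$, depending only on $\nu$ and $C$, such that for every integer $R\ge1$ there are probability measures $\mu_x$ on $V\cap B(x,bR)$, for $x\in X$, with*
$$\|\mu_x-\mu_{x'}\|_1\le K\,d(x,x')/\sqrt R.$$

*Proof.* Regard $X$ as a subset of its injective hull $E(X)$. On a maximal $(1/\theta)$-separated set, $H_{v,\theta}$ is $2C\theta$-Lipschitz. By injectivity, this restriction extends to a $2C\theta$-Lipschitz map $\tilde H_{v,\theta}\colon X\to E(X)$. The extension is within $4C$ of $H_{v,\theta}$.

Put $a=4C+2$. For $y\in E(X)$ within $4C$ of $X$, the vector $\big((a-d(y,v))_+\big)_{v\in V}\in\ell^2(V)$ has norm at least 1 and at most $\nu(2a)$ nonzero entries. Let $\xi(y)$ be its normalization. Then $\xi$ is $\kappa$-Lipschitz, where $\kappa=\sqrt{2\nu(2a)}$.

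Fix $o\in V$ and an integer $t_0>R$. For $x\in X$, run a Markov chain $v_{t_0}=o,\ v_{t_0-1},\dots,v_R$ with transitions

$$\mathbb P(v_{t-1}=w\mid v_t)=\xi\big(\tilde H_{v_t,2/t}\,x\big)(w)^2 .$$

With $b=5C+a$ we have $d(v_{t-1},x)\le(1-2/t)\,d(v_t,x)+b$. So if $d(o,x)\le bt_0$, then $d(v_t,x)\le bt$ for all $t$.

Let $P_t,P_t'$ be the laws of $(v_{t_0},\dots,v_t)$ for $x$ and $x'$. Put $\alpha_t=\sum\sqrt{P_tP'_t}\le 1$ and $d=d(x,x')$. For every $v$, the unit vectors $\xi(\tilde H_{v,2/t}x)$ and $\xi(\tilde H_{v,2/t}x')$ are within $4\kappa Cd/t$ of each other. Their inner product is therefore at least $1-8\kappa^2C^2d^2/t^2$. Summing over the last step gives

$$\alpha_{t-1}\ge\alpha_t-8\kappa^2C^2d^2/t^2.$$

As $\alpha_{t_0}=1$, we get $\alpha_R\ge1-8\kappa^2C^2d^2/R$. By Cauchy–Schwarz,

$$\|P_R-P_R'\|_1\le2\sqrt{2-2\alpha_R}\le 8\kappa Cd/\sqrt R .$$

The same bound holds for the laws of $v_R$. For large $t_0$, the law of $v_R$ is supported in the finite set $V\cap B(x,bR)$. Let $\mu_x$ be its limit as $t_0\to\infty$ along a fixed nonprincipal ultrafilter. ∎

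**Corollary 2.** *For all $L,\eta>0$ there is $S$ such that every $X\in\mathcal X$ has a random partition into pieces of diameter at most $S$, in which any given set of diameter at most $L$ lies in a single piece with probability at least $1-\eta$.*

*Proof.* We use the standard method of correlated sampling. Take independent uniform samples $(w_i,t_i)\in V\times[0,1]$, $i\ge 1$. Label $z\in X$ by $w_i$, where $i$ is the first index with $t_i<\mu_{[z]}(w_i)$. Each label class has diameter at most $2bR+2$. Points $z,z'$ get different labels with probability at most $\|\mu_{[z]}-\mu_{[z']}\|_1$. So a set of diameter at most $L$ is split with probability at most $\nu(L+2)K(L+2)/\sqrt R$. Take $R$ large. ∎

## 4. Random flattening

Call $A\subset X$ *$\varepsilon$-Euclidean* if it admits a map to $\mathbb R^n$ of distortion at most $\varepsilon$.

Call $A$ *$(k,r,S)$-parallel* if there are maps $f_a\colon B^k(r)\to X$, $a\in A$, of distortion at most $1/r$, with $f_a(0)=a$ and $d(f_a(u),f_b(u))\le S$ for all $a,b,u$.

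Both properties pass to subsets. No nonempty set is $(n+1,2,S)$-parallel, since the $n+1$ points $f_a(2e_i)$ would form a 1-separated subset of $B(a,3)$.

The next lemma moves a parallel set towards one of its flats. Each point either reaches that flat or sweeps out a new flat direction.

**Lemma 3.** *Given $k,r,S,\varepsilon$, there is $r'$ with the following property. If $A$ is nonempty and $(k,r',S)$-parallel, there are numbers $\rho_a\ge0$ and maps $G_a\colon B^k(r)\times[0,\infty)\to X$, for $a\in A$, such that:*

1. *$d(G_a(0,h),a)\le h$ and $|\rho_a-\rho_b|\le d(a,b)+\varepsilon$;*
2. *$d(G_a(u,h),G_b(u,h))\le d(a,b)+\varepsilon$;*
3. *$G_a$ has distortion at most $\varepsilon$ on $B^k(r)\times[0,\rho_a]\subset\mathbb R^{k+1}$;*
4. *the set $\{G_a(0,h):a\in A,\ h\ge\rho_a\}$ maps to $\mathbb R^k$ with distortion at most $\varepsilon$.*

*Proof.* Let $r'\ge\max(r+2S+2,1/\varepsilon)$. Fix $a_0\in A$ and put $f=f_{a_0}$. Choose $\beta_a\in B^k(r')$ with

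$$\rho_a:=d(a,f(\beta_a))\le d(a,\operatorname{im}f)+1/r'.$$

Then $\rho_a\le S+1$ and $|\beta_a|\le2S+2$. Define

$$G_a(u,h)=\sigma\big(f_a(u),\,f(\beta_a+u),\,\min(1,h/\rho_a)\big),$$

where the last argument is 1 if $\rho_a=0$. Assertions 1 and 4 are immediate.

Suppose that assertion 2 or 3 fails in a sequence of examples with $r'\to\infty$. We may assume $h\le S+1$, so all the data witnessing the failure stay bounded. Pass to an ultralimit based at $a_0$.

There $f,f_a,f_b$ become isometric embeddings of $\mathbb R^k$ at bounded pointwise distance from each other. In the parallel set $Y\times\mathbb R^k$, write $f(u)=(y_0,u)$. Then $f_a$ parametrizes a slice $\{y_a\}\times\mathbb R^k$ by a translation. Since $f(\beta_a)$ is the point of $\operatorname{im} f$ nearest to $a$, we have $f_a(u)=(y_a,\beta_a+u)$. Hence

$$G_a(u,h)=(\gamma_a(h),\beta_a+u),$$

where $\gamma_a$ runs at unit speed from $y_a$ to $y_0$, arrives at time $\rho_a$, and then stops. So assertion 3 holds in the limit with zero error.

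Next compare $(y_0,y_a,y_b)$ with a planar triangle having $y_0$ at the origin. The planar map $z\mapsto(|z|-h)_+\,z/|z|$ is 1-Lipschitz, so $d(\gamma_a(h),\gamma_b(h))\le d(y_a,y_b)$. Thus assertion 2 also holds in the limit with zero error. This is a contradiction. ∎

**Proposition 4.** *For all $L,\varepsilon>0$ there is $\Delta$ such that $X$ admits a random map $T\colon X\to X$ of displacement at most $\Delta$ with the following property. For every nonempty set $B$ of diameter at most $L$,*
$$\mathbb E\operatorname{exc}(T|_B)\le\varepsilon,\qquad \mathbb P\big(T(B)\text{ is $\varepsilon$-Euclidean}\big)\ge1-\varepsilon .$$

*Proof.* Let $\mathrm P(k)$ be the same statement with an additional integer parameter $r\ge2$, and with the event replaced by "$T(B)$ is $\varepsilon$-Euclidean or $(k,r,L+1)$-parallel". The identity map proves $\mathrm P(0)$, and $\mathrm P(n+1)$ with $r=2$ is the proposition. We show that $\mathrm P(k)$ implies $\mathrm P(k+1)$ for $k\le n$.

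Given $L,\varepsilon,r$, put $\varepsilon'=\min(\varepsilon/5,1/r)$. Make the following choices in order, with the random objects independent.

- Choose an integer $\tau\ge r$ with $(L+r+2)/(\tau-r+1)\le\varepsilon'$. Let $t$ be uniform in $\{r,\dots,\tau\}$.
- Take a random partition from Corollary 2 for $L$ and $\eta=\varepsilon'/\tau$. Let $S$ bound the diameters of its pieces, and put $L'=L+2S$.
- Take an integer $r'\ge 2$ from Lemma 3 for $(k,r,L'+1,\varepsilon')$.
- Take $T$ from $\mathrm P(k)$ for $(L',\varepsilon',r')$.

Define $T'$ on each piece $P$ as follows. If $T(P)$ is $(k,r',L'+1)$-parallel, apply Lemma 3 to it, independently of $t$, and put $T'z=G_{Tz}(0,t)$. Otherwise put $T'=T$ on $P$. In either case $d(T'z,Tz)\le\tau$.

Let $\operatorname{diam}B\le L$. Passing from $T$ to $T'$ increases the excess on $B$ by at most $\varepsilon'$ if $B$ lies in one piece, and by at most $2\tau$ otherwise. Hence $\mathbb E\operatorname{exc}(T'|_B)\le4\varepsilon'$.

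Let $B'$ be the $S$-neighbourhood of $B$. With probability at least $1-4\varepsilon'$, all of the following hold:

- $B$ lies in one piece $P$, and hence $P\subset B'$;
- $\operatorname{exc}(T|_B)\le1/2$;
- $T(B')$ is $\varepsilon'$-Euclidean or $(k,r',L'+1)$-parallel.

Condition on such a partition and such a $T$. If $T(P)$ is not parallel, then neither is $T(B')$, so $T'(B)=T(B)$ is $\varepsilon'$-Euclidean.

If $T(P)$ is parallel, then $\rho_a$ varies by at most $L+1$ over $a\in T(B)$. So with probability at least $1-\varepsilon'$, one of two cases occurs.

*Case 1: $t\ge\rho_a$ for all $a\in T(B)$.* Then $T'(B)$ is $\varepsilon'$-Euclidean by assertion 4 of Lemma 3.

*Case 2: $t+r\le\rho_a$ for all $a\in T(B)$.* By assertions 2 and 3, the maps $(u,h)\mapsto G_a(u,t+h)$ on $B^{k+1}(r)$ show that $T'(B)$ is $(k+1,r,L+1)$-parallel.

The total probability of failure is at most $5\varepsilon'\le\varepsilon$. ∎

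## 5. Removing the randomness

**Proposition 5.** *For all $L,\varepsilon>0$ there is $\Delta$ such that $X$ admits a map $\Psi\colon X\to X$ of displacement at most $\Delta$ and maps $\pi_x\colon V\cap B(x,L)\to\mathbb R^n$, for $x\in V$, with the following properties. First, $\pi_x(x)=0$ and $|\pi_x(a)|\le d(x,a)+\varepsilon$. Second, for all probability measures $\mu,\mu'$ on $V\cap B(x,L)$,*

$$\Big|\,d(\hat\mu,\hat\mu')-|\pi_x(\mu)-\pi_x(\mu')|\,\Big|\le\varepsilon,\tag{3}$$

*where $\hat\mu=\operatorname{bar}\Psi_*\mu$ and $\pi_x(\mu)=\int\pi_x\,d\mu$.*

*Proof.* Let $0<\lambda<1/2$ be small. Constants in $O(\cdot)$ depend only on $L$ and $\nu$. Take $T$ from Proposition 4 for $(2L+2,\lambda^2)$, with displacement at most $t$. Let $\bar Tz$ be the barycentre of the law of $Tz$. Then $\bar T$ has displacement at most $t$, and

$$d(\bar Tz,\bar Tz')\le\mathbb E\,d(Tz,Tz')\le d(z,z')+\lambda^2\qquad\text{if } d(z,z')\le2L+2 .$$

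Subdividing geodesics gives $d(\bar Tz,\bar Tz')\le(1+\lambda^2)d(z,z')+\lambda^2$ for all $z,z'$.

*Step 1: an almost fixed map.* Put $\Psi_0=\mathrm{id}$ and $\Psi_{i+1}x=\sigma(\bar T\Psi_ix,x,\lambda)$. By induction and convexity, $\Psi_i$ has displacement at most $t/\lambda$, and

$$d(\Psi_ix,\Psi_ix')\le d(x,x')+\lambda\qquad\text{if }d(x,x')\le L.$$

The numbers $\ell_i=\sup_xd(\Psi_{i+1}x,\Psi_ix)$ satisfy $\ell_{i+1}\le(1-\lambda/2)\ell_i+\lambda^2$. Fix $i$ with $\ell_i\le3\lambda$, and put $\Psi=\Psi_i$.

Fix $x\in V$. Let $A=V\cap B(x,L)$ and $B=B(\Psi x,L+1)$, so that $\Psi(A)\subset B$. Comparing $\Psi$ with $\Psi_{i+1}$ gives, for $a,a'\in A$,

$$d(\Psi a,\Psi a')\le\mathbb E\,d(T\Psi a,T\Psi a')+(2L+6)\lambda .\tag{4}$$

*Step 2: a chart.* Let $e=\operatorname{exc}(T|_B)$. Consider $e$ and the random variables

$$d(\Psi a,\Psi a')+e-d(T\Psi a,T\Psi a'),\qquad a,a'\in A.$$

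They are all nonnegative. By (4) and the bound $|A|\le\nu(L)$, their sum has expectation $O(\lambda)$. By Markov's inequality, there is a value of $T$ for which the sum is $O(\lambda)$ and $T(B)$ is $\lambda^2$-Euclidean.

Composing this value of $T$ with a map $T(B)\to\mathbb R^n$ of distortion at most $\lambda^2$ gives $\pi\colon B\to\mathbb R^n$. It has excess $O(\lambda)$ on all of $B$, and distortion $O(\lambda)$ on $\Psi(A)$. Translate so that $\pi(\Psi x)=0$, and put $\pi_x=\pi\circ\Psi|_A$. Then $|\pi_x(a)|\le d(x,a)+O(\lambda)$.

*Step 3: extension to barycentres.* This is an approximate form of a rigidity argument of Lang and Schroeder [LSr]. Put

$$q(\mu)=\int|\pi_x-\pi_x(\mu)|^2d\mu,\qquad v(\mu)=\operatorname{Var}\Psi_*\mu.$$

Integrating (2) gives

$$v(\mu)\le\tfrac12\iint d(\Psi a,\Psi a')^2\,d\mu\,d\mu\le q(\mu)+O(\lambda).$$

Since $\hat\mu\in B$, the bound on the excess gives

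$$q(\mu)+|\pi(\hat\mu)-\pi_x(\mu)|^2=\int|\pi(\hat\mu)-\pi_x|^2d\mu\le v(\mu)+O(\lambda).$$

Hence $v(\mu)=q(\mu)+O(\lambda)$ and $|\pi(\hat\mu)-\pi_x(\mu)|=O(\sqrt\lambda)$. The latter estimate yields

$$|\pi_x(\mu)-\pi_x(\mu')|\le d(\hat\mu,\hat\mu')+O(\sqrt\lambda).$$

Conversely, two applications of (2) give

$$d(\hat\mu,\hat\mu')^2\le\iint d(\Psi a,\Psi a')^2d\mu\,d\mu'-v(\mu)-v(\mu')=|\pi_x(\mu)-\pi_x(\mu')|^2+O(\lambda).$$

Take $\lambda$ small enough. ∎

## 6. From charts to flats

### A canonical ellipsoid

Fix $\Gamma\ge1$ and $\Lambda>0$. Let $\mathcal H$ be the set of convex 1-Lipschitz functions $h\colon\mathbb R^n\to[0,\infty)$. Write $\mathbb B=B^n(1)$, and let $\|\cdot\|$ be the Hilbert–Schmidt norm.

A pair $(m,A)$ is *admissible* for $h$ if $m\in\mathbb R^n$, $A$ is a symmetric matrix with $0<A\le\Gamma$, and $m+A\mathbb B\subset\{h\le2\}$. The admissible pairs form a convex set. Given $z$ with $h(z)\le1$, minimize

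$$F_z(m,A)=|m-z|^2-\Lambda\log\det A$$

over this set.

The pair $(z,I)$ is admissible and has value 0. On $\{F_z\le0\}$ we have $|m-z|^2\le\Lambda n\log\Gamma$ and $\det A\ge1$, hence $A\ge\Gamma^{1-n}$. So a minimizer exists, and it is unique by strict convexity. Denote it by $\mathcal E(h,z)$. The construction commutes with isometries of $\mathbb R^n$.

The next lemma says that the centre $m$ essentially moves only along axes of the maximal length $\Gamma$.

**Lemma 6.** *Given $\Gamma,\rho\ge1$ and $\delta>0$, there are $\Lambda,\eta>0$ with the following property. Let $h,h'\in\mathcal H$ and $|z|\le\rho$. Suppose that $h(0)=h'(z)=0$ and that $|h-h'|\le\eta$ on $B^n(1/\eta)$. Then $(m,A)=\mathcal E(h,0)$ and $(m',A')=\mathcal E(h',z)$ satisfy*
$$|m-m'|\le\rho+\delta,\qquad\|A-A'\|\le\delta,\qquad|(\Gamma-A)(m-m')|\le\delta .$$

*Proof. Step 1: a single function.* First suppose that $h(z)\le1$, and let $(m',A')=\mathcal E(h,z)$. Here $o(1)$ refers to $\Lambda\to\infty$, uniformly in $h$ and $z$.

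The Hessian of $-\log\det$ is at least $\Gamma^{-2}\|\cdot\|^2$ on $\{0<A\le\Gamma\}$. Adding the strong convexity inequalities at the two minimizers gives

$$|m-m'|^2+\frac{\Lambda}{2\Gamma^2}\|A-A'\|^2\le\langle m'-m,z\rangle .$$

So $|m-m'|\le\rho$ and $\|A-A'\|=o(1)$.

Put $v=(m'-m)/2$, $\bar m=(m+m')/2$ and $\theta=1-\Gamma^{n-1}\|A-A'\|=1-o(1)$. Comparing support functions shows that $\theta A\mathbb B\subset A\mathbb B\cap A'\mathbb B$. Therefore

$$\bar m+[-v,v]+\theta A\mathbb B\subset\{h\le2\}.$$

Let $G=A^2+vv^{\mathsf T}$. Support functions also show that $\sqrt G\,\mathbb B\subset A\mathbb B+[-v,v]$. Hence $(\bar m,\hat A)$ is admissible, where $\hat A=\theta\min(\sqrt G,\Gamma)$ and the minimum is applied to eigenvalues. Testing both minimizers against this pair gives

$$\Lambda\,(2\log\det\hat A-\log\det A-\log\det A')\le2\langle v,z\rangle-2|v|^2\le\rho^2/2 .$$

Let $\alpha_i$ and $\gamma_i$ be the ordered eigenvalues of $A^2$ and of $\min(G,\Gamma^2)$. The last inequality gives $\sum_i\log(\gamma_i/\alpha_i)\le o(1)$. Since $\gamma_i\ge\alpha_i$ by monotonicity of eigenvalues, $\gamma_i-\alpha_i=o(1)$ for each $i$.

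Put $Y=\Gamma^2-A^2\ge0$. For $0<\tau\le1$, monotonicity of eigenvalues gives

$$\|Y\|^2-o(1)\le\sum_i(\Gamma^2-\gamma_i)^2=\|(Y-vv^{\mathsf T})_+\|^2\le\|Y-\tau vv^{\mathsf T}\|^2 .$$

Expanding the right side, $2\tau\langle Yv,v\rangle\le\tau^2\rho^4+o(1)$. As $\tau$ is arbitrary, $\langle Yv,v\rangle=o(1)$. Finally, $|(\Gamma-A)v|^2\le\langle Yv,v\rangle$. Fix $\Lambda$ so that all three conclusions hold in this situation with $\delta/2$ in place of $\delta$.

*Step 2: changing the function.* With locally uniform convergence, the set

$$\{(h,z):h\in\mathcal H,\ |z|\le\rho,\ h(z)\le1\}$$

is compact and metrizable. We claim that $\mathcal E$ is continuous on it. Let $(h_i,z_i)\to(h,z)$. The minimizers stay in a compact set, and their limit points are admissible for $h$. If $(m,A)$ is admissible for $h$ and $0<\theta<1$, then $(z+\theta(m-z),\theta A)$ is admissible for $h_i$ for large $i$. So every limit point is the unique minimizer, which proves the claim.

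Thus $\mathcal E$ is uniformly continuous. For small $\eta$, the hypotheses give $h(z)\le1$, and $\mathcal E(h',z)$ is as close to $\mathcal E(h,z)$ as we wish. ∎

### Coherent flats

From now on $c=6$. A *flat* will mean a continuous map $\psi$ from a convex Euclidean set to $X$, of distortion at most $c$, such that

$$d\big(\psi((1-\theta)u+\theta w),\,\sigma(\psi u,\psi w,\theta)\big)\le c\qquad(0\le\theta\le1).$$

Flats $\psi,\psi'\colon B^k(D)\to X$ are *$s$-adjacent* if there is an isometry $g$ of $\mathbb R^k$ with $|g(0)|\le s$ such that $d(\psi(gu),\psi'(u))\le c$ whenever $u,gu\in B^k(D)$. This relation is reflexive and symmetric. It is essential that the error $c$ does not depend on $s$.

**Proposition 7.** *For all $s,D\ge1$ there is $\Delta$ such that $V$ can be partitioned into at most $(n+1)^2$ sets $Z$ of the following kind. There are $k\le n$ and flats $\psi_x\colon B^k(D)\to X$, for $x\in Z$, with $d(x,\psi_x(0))\le\Delta$, such that $\psi_x$ and $\psi_{x'}$ are $(s+2)$-adjacent whenever $d(x,x')\le s$.*

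*Proof.* Put $\Gamma=2D$ and $\rho=s+1$. Choose, in this order: a small $\delta$; numbers $\Lambda,\eta$ from Lemma 6; a large integer $J$; a small $\varepsilon_1$; and a small $\varepsilon$. Apply Proposition 5 with $L=(J+1)s$ and $\varepsilon$.

For $x\in V$ and $1\le j\le J+1$, let $P_j(x)$ be the convex hull of $\pi_x(V\cap B(x,js))$. Put

$$h_x=\frac1J\sum_{j=1}^J\operatorname{dist}(\cdot,P_j(x)),\qquad C_x=\{h_x\le2\},\qquad (m_x,A_x)=\mathcal E(h_x,0).$$

The set $C_x$ lies in the 2-neighbourhood of $P_J(x)$.

*Step 1: mapping back to $X$.* Triangulate the polytope $P_{J+1}(x)$ using only its vertices. Barycentric coordinates give a continuous choice of probability measures $\mu_u$ on $V\cap B(x,L)$ with $\pi_x(\mu_u)=u$. For $w\in\mathbb R^n$ put $\varphi_x(w)=\hat\mu_u$, where $u$ is the point of $P_{J+1}(x)$ nearest to $w$.

By (3), every probability measure $\mu$ on $V\cap B(x,L)$ satisfies

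$$d(\varphi_x(w),\hat\mu)\le|w-\pi_x(\mu)|+\varepsilon .\tag{5}$$

On $P_{J+1}(x)$, the map $\varphi_x$ has distortion at most $\varepsilon$. For small $\varepsilon$, the CAT(0) inequality

$$d(z,\sigma(a,b,\theta))^2\le(1-\theta)d(z,a)^2+\theta d(z,b)^2-\theta(1-\theta)d(a,b)^2$$

then shows that $\varphi_x$ respects geodesics there up to an error of $1/2$. Projection to $P_{J+1}(x)$ moves points of $C_x$ by at most 2. So on $C_x$ the distortion is at most $4+\varepsilon$ and the error for geodesics is at most 3. Thus $\varphi_x|_{C_x}$ is a flat.

*Step 2: changing charts.* Let $d(x,x')\le s$. By (3), the maps $\pi_x$ and $\pi_{x'}$ induce the same distances on their common domain, up to $2\varepsilon$. Their images have bounded cardinality and diameter. By compactness, for small $\varepsilon$ there is an isometry $g$ of $\mathbb R^n$ with $|g\pi_{x'}-\pi_x|\le\varepsilon_1$ on the common domain. In particular, $|g(0)|\le s+1$.

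For $j\le J$, the set $gP_j(x')$ lies within $\varepsilon_1$ of $P_{j+1}(x)$, and $P_j(x)$ lies within $\varepsilon_1$ of $gP_{j+1}(x')$. Shifting the index of summation gives

$$|h_x(w)-h_{x'}(g^{-1}w)|\le(|w|+s+1)/J+\varepsilon_1 .$$

For large $J$ and small $\varepsilon_1$, Lemma 6 therefore applies to $h=h_x$, $h'=h_{x'}\circ g^{-1}$ and $z=g(0)$. With $g_0$ the linear part of $g$, it gives

$$|m_x-gm_{x'}|\le s+2,\quad\|A_x-g_0A_{x'}g_0^{-1}\|\le\delta,\quad|(\Gamma-A_x)(m_x-gm_{x'})|\le\delta.\tag{6}$$

If $u\in C_{x'}$, choose $\mu$ on $V\cap B(x',Js)$ with $|u-\pi_{x'}(\mu)|\le2$. Applying (5) at both $x$ and $x'$ gives

$$d(\varphi_x(w),\varphi_{x'}(u))\le|w-gu|+5\qquad(w\in\mathbb R^n,\ u\in C_{x'}).\tag{7}$$

*Step 3: the long axes.* Fix $n+1$ disjoint open intervals of length $D/(n+1)$ in $(D,2D)$. For each $x$, choose one of them, $I_x$, containing no eigenvalue of $A_x$. Let $E_x$ be the span of the eigenvectors with eigenvalue above $I_x$. Partition $V$ according to $I_x$ and $k=\dim E_x$.

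Choose a linear isometry $\iota_x\colon\mathbb R^k\to E_x$ and define

$$\psi_x(u)=\varphi_x(m_x+\iota_xu),\qquad|u|\le D .$$

This is a flat, because $m_x+\iota_xB^k(D)\subset m_x+A_x\mathbb B\subset C_x$. The distance from $x$ to $\psi_x(0)$ is at most $L$ plus the displacement of $\Psi$.

Let $x,x'$ lie in the same part, with $d(x,x')\le s$. Spectral projection is uniformly continuous on the compact set of matrices $0\le A\le\Gamma$ having no eigenvalue in $I_x$. So by (6), $g_0E_{x'}$ is arbitrarily close to $E_x$ when $\delta$ is small. Also by (6),

$$\operatorname{dist}(gm_{x'}-m_x,E_x)\le(n+1)\delta/D.$$

Hence, if $\delta$ is small in terms of $D$ and $n$, there are $u_0\in B^k(s+2)$ and $g_1\in O(k)$ with

$$\big|m_x+\iota_x(u_0+g_1u)-g(m_{x'}+\iota_{x'}u)\big|\le1\qquad(|u|\le D).$$

By (7), the isometry $u\mapsto u_0+g_1u$ shows that $\psi_x$ and $\psi_{x'}$ are $(s+2)$-adjacent. ∎

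## 7. Covering a family of flats

**Proposition 8.** *There is $N$, depending only on $\nu$, such that for every $s\ge1$ there is $D\ge s$ with the following property. Let $k\le n$, and let $\psi_x\colon B^k(D)\to X$, $x\in Z$, be a finite family of flats. Make $Z$ a graph using $s$-adjacency. Then $Z$ has a cover such that every clique meets at most $N$ members, and the centres $\psi_x(0)$ in each member form a set of diameter at most $2s+42$.*

Write $p(x)=\psi_x(0)$ and $v(x)=[p(x)]$. If $k=0$, partition $Z$ according to $v(x)$; a clique then meets at most $\nu(c+1)$ parts. So assume $k\ge1$.

By convexity of the metric, any two flats satisfy

$$d\big(\psi((1-\theta)u+\theta w),\psi'((1-\theta)u'+\theta w')\big)\le(1-\theta)d(\psi u,\psi'u')+\theta\, d(\psi w,\psi'w')+2c.\tag{8}$$

For $r\le D$ define the pseudometric

$$d_r(\psi,\psi')=\min_{g\in O(k)}\ \max_{|u|\le r}\ d(\psi(u),\psi'(gu)).$$

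It is nondecreasing in $r$. Adjacent flats satisfy $d_{D-s}\le s+2c$. If $W\ge4c$ and the centres of $\psi,\psi'$ are within $W$ of each other, then (8) gives

$$d_r(\psi,\psi')\le10W\ \Longrightarrow\ d_{r/20}(\psi,\psi')\le2W.\tag{9}$$

We first colour the flats near one point according to their directions.

**Lemma 9.** *There are $N_1,W_0$, depending only on $\nu$, such that for all $W,r\ge1$ there is $r'\ge r$ with the following property. If $D\ge r'$ and $v\in V$, then each flat with centre in $B(v,1)$ can be given a label and one of $N_1$ colours so that:*

*(a) flats of the same colour with $d_{r'}\le2W$ have the same label;*

*(b) flats with the same label satisfy $d_r\le W_0$.*

*Proof.* Constants in $O(\cdot)$ depend only on $n$. Let $a=2(3c+7)$ and $r'\ge\max(ac,2r)$. For $t\le r'$ and $u\in B^k(1)$ put

$$\psi^t(u)=\sigma(v,\psi(r'u),t/r').$$

Then

$$d(\psi^t(u),\psi(tu))\le c+1,\qquad d(\psi^t(u),\psi'^{\,t}(u'))\le\tfrac t{r'}\,d(\psi(r'u),\psi'(r'u')).\tag{10}$$

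Let $Q=V\cap B(v,a+3)$. Let $\gamma>0$ be the volume of the part of $B^k(1)$ within $1/a$ of a fixed unit vector. For $q\in Q$ define

$$\omega_q(u)=\big(4-d(\psi^a(u),q)\big)_+,\qquad \zeta_q=\frac{\int_{B^k(1)}u\,\omega_q(u)\,du}{\max\big(\gamma,\int_{B^k(1)}\omega_q\big)}\in B^k(1).$$

The label of $\psi$ is the tuple $\big([\psi^{2r}(\zeta_q)]\big)_{q\in Q}$. Its colour is the tuple of colours of these points in a fixed 3-proper colouring of $V$. There are at most $N_1=\nu(3)^{\nu(a+3)}$ colours. Labels and colours are unchanged when $\psi$ is reparametrized by $O(k)$.

(a) Reparametrize so that $\psi$ and $\psi'$ are within $2W$ on $B^k(r')$. By (10), $|\omega_q-\omega_q'|\le2Wa/r'$, and hence $|\zeta_q-\zeta'_q|=O(W/r')$. By (10) again,

$$d\big(\psi^{2r}(\zeta_q),\psi'^{\,2r}(\zeta'_q)\big)=O(rW/r').$$

For large $r'$ this is at most 1. Corresponding entries of the two labels are then within 3 of each other and have the same colour, so they coincide.

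(b) We first show that the convex hull of the $\zeta_q$ contains $B^k(1/2)$. Let $|u_0|=1$ and $q=[\psi^a(u_0)]$, which lies in $Q$. If $|u-u_0|\le1/a$, then (10) gives $\omega_q(u)\ge1$. Hence $\int\omega_q\ge\gamma$. If $\omega_q(u)>0$, then

$$a|u-u_0|\le5+2(c+1)+c=a/2.$$

Thus $|\zeta_q-u_0|\le1/2$, and so $\langle\zeta_q,u_0\rangle\ge1/2$. As $u_0$ was arbitrary, the convex hull contains $B^k(1/2)$.

Now suppose that $\psi,\psi'$ have the same label. Then $d(\psi(2r\zeta_q),\psi'(2r\zeta'_q))\le2c+4$ for all $q$. Write each $u\in B^k(r)$ as a convex combination of $k+1$ of the points $2r\zeta_q$. Let $f(u)$ be the same combination of the points $2r\zeta_q'$. Applying (8) $k$ times gives $d(\psi(u),\psi'(f(u)))=O(1)$.

So $f$ has distortion $O(1)$, and $|f(0)|=O(1)$. By polarization,

$$\langle f(u),f(u')\rangle=\langle u,u'\rangle+O(r).$$

The vectors $f(re_i)/r$ therefore have Gram matrix $I+O(1/r)$. By polar decomposition, they are within $O(1/r)$ of $ge_i$ for some $g\in O(k)$. Hence $\langle f(u),ge_i\rangle=\langle u,e_i\rangle+O(1)$, that is, $|f(u)-gu|=O(1)$. This proves $d_r(\psi,\psi')=O(1)$. ∎

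We combine these colourings by the argument of the finite union theorem for asymptotic dimension [BD].

**Lemma 10.** *Let $W\ge\max(W_0,s+2c,4c)$ and $R_1\ge1$. If $D$ is large enough in terms of $s,W,R_1$, then $Z$ has a colouring with $N_1$ colours and the following property. If the centres along a monochromatic path form a set of diameter at most $W$, then the ends of the path satisfy $d_{R_1}\le2W$.*

*Proof.* Take a $(W+2)$-proper colouring of $V$ with values in $\{1,\dots,M\}$, where $M=\nu(W+2)$. Call its value at $v(x)$ the *type* of $x$.

Recursively put $r_i=20R_i$, take $r_i'$ from Lemma 9 for $(W,r_i)$, and put $R_{i+1}=20r_i'$. Assume $D\ge R_{M+1}+s$. Colour each $x$ of type $i$ using Lemma 9 at $v(x)$, with the radii $r_i,r_i'$.

We show by downward induction on $i$ that the ends of a path as in the statement satisfy $d_{R_i}\le2W$, provided that all its types are at least $i$. For $i=M+1$ this is vacuous. If type $i$ does not occur, the inductive hypothesis suffices.

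Otherwise, all vertices of type $i$ on the path have the same $v(x)$, by properness. Two successive such vertices are either adjacent or joined by an edge, a subpath of higher types, and another edge. So they satisfy $d_{R_{i+1}}\le4W$, and hence $d_{r_i'}\le2W$ by (9). By Lemma 9(a), all vertices of type $i$ have the same label. By Lemma 9(b), the first and last of them satisfy $d_{r_i}\le W$.

The initial and final parts of the path each contribute at most $3W$ to $d_{r_i}$. So the ends satisfy $d_{r_i}\le7W$, and (9) completes the induction. ∎

*Proof of Proposition 8.* Put

$$b=2c+3,\qquad R=2s+3c+b+1,\qquad M'=\nu(2R).$$

Let $W_i=2R(M'+1-i)$ for $1\le i\le M'$, and put

$$W=\max(W_0,2W_1),\qquad\tau=4W+4s+c,\qquad R_1=2s(\tau+1).$$

Choose $D$ and a colouring of $Z$ by Lemma 10. We cover each colour class $Z_0$ separately.

*The cover.* Take a $2R$-proper colouring of $V$ with values in $\{1,\dots,M'\}$, and let $i(x)$ be its value at $v(x)$. For $x\in Z_0$, let $K(x)$ be the component of $x$ in the subgraph induced on

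$$\{y\in Z_0:\ d(p(y),v(x))\le W_{i(x)}\}.$$

Put

$$U(x)=\{y\in K(x):\ d\big(p(y),\psi_x(B^k(s))\big)\le b\}.$$

Go through $Z_0$ in order of nondecreasing $i(x)$. *Select* $x$ unless it lies in $U(x')$ for some previously selected $x'$. The sets $U(x)$ with $x$ selected cover $Z_0$. The centres in $U(x)$ lie within $s+c+b=s+21$ of $p(x)$.

Fix a nonempty clique in $Z_0$ and a vertex $y_0$ of it. Let $\Sigma$ be the set of selected $x$ for which $U(x)$ meets the clique. We must bound $|\Sigma|$.

*Separation.* For $x\in\Sigma$ we have $d(p(y_0),v(x))\le R$. Since $y_0$ is adjacent to a vertex of $K(x)$, it follows that $y_0\in K(x)$.

Let $x,x'\in\Sigma$, with $x$ selected before $x'$. Then $d(v(x),v(x'))\le2R$. If $i(x)=i(x')$, then $v(x)=v(x')$, and so $K(x')=K(x)$. Otherwise $W_{i(x)}\ge W_{i(x')}+2R$. Then $K(x')\subset K(x)$, because $K(x')$ is connected and contains $y_0$.

In both cases $x'\in K(x)$. Since $x'$ was selected,

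$$d\big(p(x'),\psi_x(B^k(s))\big)>b.\tag{11}$$

*Packing.* Each $x\in\Sigma$ is joined to $y_0$ by a path in $K(x)$. By Lemma 10, we may reparametrize $\psi_x$ by $O(k)$ so that it is within $2W$ of $\psi_{y_0}$ on $B^k(R_1)$. This does not affect (11).

Let $\psi,\psi'$ be any two of these flats, allowing $\psi_{y_0}$, and let $u,u',z\in B^k(2s)$. Then $d(\psi(u+\tau z),\psi'(u'+\tau z))\le\tau$. So (8) with $\theta=1/\tau$ gives

$$d(\psi(u+z),\psi'(u'+z))\le d(\psi(u),\psi'(u'))+2c+1.\tag{12}$$

For $x\in\Sigma$, choose $y\in U(x)$ in the clique. Then $p(y)$ is within $b$ of some $\psi_x(u)$ and within $c$ of some $\psi_{y_0}(u')$, where $|u|,|u'|\le s$. Put $u_x=u-u'\in B^k(2s)$. By (12),

$$d(\psi_x(u_x),p(y_0))\le b+3c+1=34 .$$

Partition $B^k(2s)$ into at most $9^k$ sets of diameter at most $s$. Suppose that $|\Sigma|>9^k\nu(35)$. Then there are $x,x'\in\Sigma$, with $x$ selected before $x'$, such that

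$$|u_x-u_{x'}|\le s,\qquad[\psi_x(u_x)]=[\psi_{x'}(u_{x'})].$$

By (12) with $z=-u_{x'}$,

$$d\big(\psi_x(u_x-u_{x'}),p(x')\big)\le2+2c+1=b .$$

This contradicts (11). Summing over the colour classes, we may take $N=9^n\nu(35)N_1$. ∎

## 8. Proof of Theorem A

Let $s\ge1$, and first let $X\in\mathcal X$. Take $D$ from Proposition 8 for the scale $s+4$. Apply Proposition 7 with the parameters $s+2$ and $D$. Cover each of the resulting sets $Z\subset V$ using Proposition 8.

This gives a cover of $V$ by sets of diameter at most $2\Delta+2(s+4)+42$. A subset of $V$ of diameter at most $s+2$ meets each $Z$ in a clique. It therefore meets at most

$$N_*=(n+1)^2N$$

members of the cover.

Shrink the cover to a partition and pull it back by $z\mapsto[z]$. We obtain a partition of $X$ in which every set of diameter at most $s$ meets at most $N_*$ pieces. The diameters of the pieces are at most a constant $\Delta_*(s,\nu)$, and $N_*$ depends only on $\nu$.

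Now let $X$ be any CAT(0) space of bounded geometry. After completing and rescaling, we may assume that $X$ is complete and satisfies (1). The balls $B(o,j)$, $j\in\mathbb N$, are convex, so they belong to $\mathcal X$ and have partitions as above.

Let $V$ be a maximal 1-separated subset of $X$. It is countable. By a diagonal argument, the equivalence relations induced on the sets $V\cap B(o,j)$ converge pointwise along a subsequence. The limit is a partition of $V$ into sets of diameter at most $\Delta_*$. A subset of $V$ of diameter at most $s$ is finite, so it meets at most $N_*$ pieces.

Since $s$ was arbitrary,

$$\operatorname{asdim}X=\operatorname{asdim}V\le N_*-1.$$

The statement for groups follows from the Švarc–Milnor lemma. ∎

## References

[AB] S. Adams, W. Ballmann, *Amenable isometry groups of Hadamard spaces*, Math. Ann. 312 (1998).

[BCGO1] M. Blufstein, V. Chepoi, H. Gui, D. Osajda, *Fit systolic groups, exactly*, arXiv:2602.16472.

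[BCGO2] M. Blufstein, V. Chepoi, H. Gui, D. Osajda, *Assouad–Nagata dimension of systolic complexes with almost flat intervals*, arXiv:2611.05763.

[BD] G. Bell, A. Dranishnikov, *On asymptotic dimension of groups*, Algebr. Geom. Topol. 1 (2001).

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BLR] A. Bartels, W. Lück, H. Reich, *Equivariant covers for hyperbolic groups*, Geom. Topol. 12 (2008).

[DJ] A. Dranishnikov, T. Januszkiewicz, *Every Coxeter group acts amenably on a compact space*, Topology Proc. 24 (1999).

[DS] J. Dymara, T. Schick, *Buildings have finite asymptotic dimension*, Russ. J. Math. Phys. 16 (2009).

[FO] T. Fukaya, S. Oguni, *A coarse Cartan–Hadamard theorem with application to the coarse Baum–Connes conjecture*, arXiv:1705.05588.

[Gr] M. Gromov, *Asymptotic invariants of infinite groups*, LMS Lecture Note Ser. 182, 1993.

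[JL1] M. Jørgensen, U. Lang, *Geodesic spaces of low Nagata dimension*, Ann. Fenn. Math. 47 (2022).

[JL2] M. Jørgensen, U. Lang, *A combinatorial higher-rank hyperbolicity condition*, arXiv:2206.08153.

[KL] B. Kleiner, B. Leeb, *Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings*, Publ. Math. IHÉS 86 (1997).

[La] U. Lang, *Injective hulls of certain discrete metric spaces and groups*, J. Topol. Anal. 5 (2013).

[LSl] U. Lang, T. Schlichenmaier, *Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions*, Int. Math. Res. Not. (2005).

[LSr] U. Lang, V. Schroeder, *Kirszbraun's theorem and metric spaces of bounded curvature*, Geom. Funct. Anal. 7 (1997).

[OP] D. Osajda, P. Przytycki, *Boundaries of systolic groups*, Geom. Topol. 13 (2009).

[Oz] N. Ozawa, *Amenable actions and exactness for discrete groups*, C. R. Acad. Sci. Paris 330 (2000).

[PS] P. Papasoglu, E. Swenson, *Asymptotic dimension of 3-dimensional CAT(0) manifolds*, arXiv:2609.01819.

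[St] K.-T. Sturm, *Probability measures on metric spaces of nonpositive curvature*, Contemp. Math. 338 (2003).

[Wr] N. Wright, *Finite asymptotic dimension for CAT(0) cube complexes*, Geom. Topol. 16 (2012).

[Yu] G. Yu, *The coarse Baum–Connes conjecture for spaces which admit a uniform embedding into Hilbert space*, Invent. Math. 139 (2000).
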